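\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Existence and nonexistence of strong solutions to planar\\
stochastic differential equations with a critical drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension $N\ge3$, the equation $dX=b(X)\,dt+dW$ has a unique strong solution for every drift $b\in L^N$.
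We show that this is false for $N=2$.
There is a compactly supported drift $b\in L^2(\R^2)$, smooth away from the origin,
for which solutions exist and are unique in law,
but pathwise uniqueness fails and no solution is strong, whatever the starting point.
Its singularity has size $|x|^{-1}|\log|x||^{-1}$.
We also show that this size is the threshold.
By real interpolation estimates for the heat semigroup, we prove strong well-posedness
for time-dependent drifts that are small in the corresponding weak Zygmund space.
In particular, the equation is strongly well posed for all drifts in $L^2(\log L)^\alpha$ if and only if $\alpha\ge1$.
\end{abstract}

\section{Introduction}
This paper concerns the stochastic differential equation
\begin{equation}
\tag{P}\label{P}
\left\{
\begin{array}{ll}
dX_t=b(t,X_t)\,dt+dW_t, & t>0,\\[3pt]
X_0=x\in\R^N, &
\end{array}
\right.
\end{equation}
where $W$ is a standard Brownian motion in $\R^N$ and $b$ is a Borel vector field, in general unbounded.
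Zvonkin~\cite{Zv} and Veretennikov~\cite{Ve} discovered that the noise makes \eqref{P} uniquely solvable for very rough drifts.
Many later papers have enlarged the class of such drifts (see, e.g., \cite{BFGM,KM,Kr2,Kr3,KR,Nam,RZ}).
Here we settle the case $N=2$, $b\in L^2$, in the negative,
and we find the logarithmic correction of $L^2$ at which the answer changes.

\begin{definition}\label{D}
Let $I=[0,T]$ or $I=[0,\infty)$.
A solution to \eqref{P} on $I$ is a continuous adapted process $X$,
on a filtered probability space carrying a Brownian motion $W$ for that filtration, such that almost surely
$$
\int_0^t|b(s,X_s)|\,ds<\infty,\qquad X_t=x+\int_0^tb(s,X_s)\,ds+W_t,\qquad t\in I.
$$
It is strong if it is adapted to the completed filtration of $W$.
It is admissible if, for some $\alpha>1$, $\int_0^t|b(s,X_s)|^\alpha ds<\infty$ almost surely for all $t\in I$.
A pair of solutions consists of two solutions on the same filtered space with the same $W$.
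Problem~\eqref{P} is strongly well posed on $[0,T]$ if, for every $x$, it has an admissible strong solution,
and in every pair of admissible solutions starting at $x$ the two processes coincide.
\end{definition}

The standard assumption on $b$ is the Ladyzhenskaya--Prodi--Serrin condition
$b\in L^q(0,T;L^p)$ with $N/p+2/q\le1$.
The next theorem collects results of Krylov and R\"ockner~\cite{KR}, Krylov~\cite{Kr2}, and R\"ockner and Zhao~\cite{RZ}.
It is not used in our proofs.

\begin{theorem}\label{T1}
In each of the following cases, \eqref{P} has a strong solution for every $x\in\R^N$,
and it is pathwise unique among solutions satisfying a suitable integrability condition.
\begin{itemize}
\item[{\rm(1)}] {\rm(Subcritical case)} $b\in L^q(0,T;L^p)$ with $p,q\in(2,\infty)$ and $N/p+2/q<1$.
\item[{\rm(2)}] {\rm(Critical case)} $N\ge3$ and $b\in L^q(0,T;L^p)$ with $p,q\in(2,\infty)$ and $N/p+2/q=1$.
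\item[{\rm(3)}] {\rm(Endpoint case)} $N\ge3$ and $b\in C([0,T];L^N)$. In particular, $b\in L^N$ may be independent of time.
\end{itemize}
\end{theorem}

The critical case was treated earlier for almost every starting point by Beck, Flandoli, Gubinelli and Maurelli~\cite{BFGM},
and under a Lorentz condition in time by Nam~\cite{Nam}.
For $N\ge3$, assertion~(3) has been extended to Morrey spaces with exponent larger than $2$ by Krylov~\cite{Kr3},
and to form-bounded drifts with small form bound by Kinzebulatov and Madou~\cite{KM}.
In the opposite direction, Hess-Childs and Rowan~\cite{HR} constructed time-dependent drifts of negative H\"older regularity
for which uniqueness in law holds and pathwise uniqueness fails.

For $N=2$ and $b\in L^2$, weak solutions exist (see \cite{Kr1}).
To our knowledge it has remained open whether assertion~(3) holds for $N=2$, even for time-independent drifts.
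The case is doubly critical. The exponent $2$ is critical for the scaling,
and it is also the smallest exponent for which $|b|^2$ is locally integrable.

Ishige, Kawakami and Takada~\cite{IKT} dealt with the same coincidence for the equation
$$
\partial_tu+(-\Delta)^{\theta/2}u=|u|^{p-1}u+\mu,\qquad p=N/(N-\theta),
$$
where the scaling forces the nonlinear term into $L^1$.
They replaced Lebesgue spaces by weak Zygmund spaces fitted to the threshold singularity $\mu_c$ of \cite{HIT}.
They then estimated time integrals of the semigroup by cutting them at a time which depends on the level,
following the real interpolation argument of Meyer~\cite{Me} and Yamazaki~\cite{Ya}.
For $N=2$ and $\theta=1$ one has $p=2$ and
\begin{equation}\label{muc}
\mu_c(x)=|x|^{-2}\left[\log\left(e+|x|^{-1}\right)\right]^{-2}.
\end{equation}
We carry this idea over to \eqref{P}, with $|b|^2$ in the role of $\mu$.
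Smallness of $|b|^2$ in the space fitted to $\mu_c$ gives strong well-posedness,
and a drift with $|b|^2$ comparable to $\mu_c$ near the origin gives the counterexample.

\subsection{Zygmund spaces}
Function spaces are over $\R^2$ unless stated otherwise.
We write $B(x,r)$ for open balls, $\chi_E$ for the indicator of a set $E$, and $|E|$ for its measure.
Let $f^*$ be the non-increasing rearrangement of $|f|$, and let $\|f\|_{L^{q,\infty}}:=\sup_{s>0}s^{1/q}f^*(s)$.
Put $\Phi(s):=\log(e+s)$. For $\alpha\ge0$ we use the following quantities, normalized as in \cite{IKT}:
\begin{gather*}
\|f\|_{L^2(\log L)^\alpha}^2:=\int_0^\infty\Phi(s^{-1})^\alpha f^*(s)^2\,ds,
\qquad
\|f\|_{L^{2,\infty}(\log L)^\alpha}^2:=\sup_{s>0}\,s\,\Phi(s^{-1})^\alpha f^*(s)^2,\\
\|f\|_{\fL}^2:=\sup_{s>0}\,\Phi(s^{-1})\int_0^sf^*(\tau)^2\,d\tau .
\end{gather*}
Each space consists of the functions for which its quantity is finite.
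The last one is the space $\fL^{2,\infty}(\log\fL)^1$ of Ioku, Ishige and Kawakami~\cite{IIK}.
Thus $\|b\|_\fL^2$ is the norm of $|b|^2$ in $\fL^{1,\infty}(\log\fL)^1$,
the space whose uniformly local version is used for $\mu$ in \cite{IKT} when $N=2$ and $\theta=1$.

\subsection{Main results}
The first result answers the question above. We write $x^\perp:=(-x_2,x_1)$.

\begin{theorem}\label{T2}
Let $N=2$, $1<a<\omega$, and $\varepsilon>0$.
There is a time-independent drift $b\in C^\infty(\R^2\setminus\{0\})$, supported in $B(0,\varepsilon)$, with $\|b\|_{L^2}\le\varepsilon$ and
\begin{equation}\label{asym}
b(x)=\frac{-ax+\omega x^\perp}{|x|^2\log(1/|x|)}+O\left(\frac1{|x|(\log|x|)^2}\right)\quad\text{as }x\to0,
\end{equation}
such that the following hold for every starting point $x\in\R^2$ and every $T>0$.
\begin{itemize}
\item[{\rm(1)}] Problem~\eqref{P} has a solution on $[0,\infty)$. All solutions are admissible and have the same law.
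\item[{\rm(2)}] There is a pair $(X,Y)$ of solutions starting at $x$ with $\PP(X\not\equiv Y\text{ on }[0,T])>0$.
If $x=0$, this probability can be taken equal to $1$.
\item[{\rm(3)}] Problem~\eqref{P} has no strong solution on $[0,T]$.
\end{itemize}
\end{theorem}

It follows that Morrey conditions for strong well-posedness cannot be extended to the exponent~$2$, in any dimension $N\ge2$.

\begin{corollary}\label{C1}
Let $N\ge2$ and $\varepsilon>0$. There is a time-independent drift $b$ on $\R^N$ with
$$
\sup_{y\in\R^N,\ r>0}\ r^{2-N}\int_{B(y,r)}|b|^2\,dx\le\varepsilon
$$
for which pathwise uniqueness of admissible solutions fails on every interval $[0,T]$ and from every starting point.
\end{corollary}

The second result shows that the singularity in \eqref{asym} cannot be weakened.

\begin{theorem}\label{T3}
There is an absolute constant $\varepsilon_0\in(0,1)$ with the following property.
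Let $N=2$, $T\in(0,\infty)$, and $b=b_1+b_2$, where $b_1,b_2$ are Borel, $b_2$ is bounded, and
\begin{equation}\label{small}
\sup_{0\le t\le T}\|b_1(t)\|_{\fL}\le\varepsilon_0 .
\end{equation}
Then \eqref{P} is strongly well posed on $[0,T]$.
\end{theorem}

Together the two theorems decide the problem in both Zygmund scales.

\begin{corollary}\label{C2}
Let $N=2$, $T\in(0,\infty)$, and $\alpha\ge0$, and consider time-independent drifts.
\begin{itemize}
\item[{\rm(1)}] Problem~\eqref{P} is strongly well posed on $[0,T]$ for all $b\in L^2(\log L)^\alpha$ if and only if $\alpha\ge1$.
\item[{\rm(2)}] It is strongly well posed on $[0,T]$ for all $b\in L^{2,\infty}(\log L)^\alpha$ if and only if $\alpha>2$.
For $\alpha=2$ it is strongly well posed if $\|b\|_{L^{2,\infty}(\log L)^2}$ is small enough.
\end{itemize}
\end{corollary}

\begin{remark}
Uniqueness in Theorem~\ref{T3} is proved among admissible solutions, and we do not know whether this restriction can be removed.
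The solutions in Theorem~\ref{T2} are admissible, so the two theorems concern the same class.
We do not claim that $\varepsilon_0$ or the range $1<a<\omega$ is optimal.
\end{remark}

We describe the proofs.
The inward part of \eqref{asym} is strong enough to bring the process to the origin, which planar Brownian motion never visits.
The rotation stretches the distance between two nearby solutions, and it outweighs the contraction due to the inward part when $\omega>a$.
During visits to the origin this stretching accumulates so fast that two solutions separate from distance zero.
To prove this, we choose $b$ so that the complex function
$$
\Psi(x)=x\,\bigl(\log(1/|x|)\bigr)^{-a+i\omega}
$$
turns solutions into local martingales, as in Zvonkin's method~\cite{Zv}.
We then show that $\log|\Psi(X)-\Psi(Y)|$, after adding two bounded correctors, is a local submartingale with an explicit lower bound on its drift.

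This mechanism has relatives.
For planar isotropic Brownian flows, the top Lyapunov exponent is positive when the solenoidal part dominates the potential part \cite{BH,LJ}.
Splitting of trajectories in rough white-in-time fields is studied in \cite{LR},
Lyapunov functions near the diagonal are used in \cite{BS},
and planar diffusions that are driven into a point appear in \cite{FJ}.

For Theorem~\ref{T3}, the cutting argument of \cite{IKT,Me,Ya} yields two estimates.
One controls the occupation measure of a solution. The other gives
$$
\|fv\|_{L^2}\le C\|f\|_\fL\|v\|_{H^1}.
$$
This inequality belongs to the classical theory of limiting Sobolev embeddings \cite{BW,Ha,Ma}.
It says that \eqref{small} is a condition of form-boundedness, so Theorem~\ref{T3} is a planar counterpart of \cite{KM}.
We combine it with a parabolic system for the moments of the derivative of the flow, a device taken from \cite{BFGM},
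and with Alekseev's formula~\cite{Al}.

Section~2 collects facts on rearrangements and on drifts with one singular point.
Section~3 contains the interpolation estimates.
Theorem~\ref{T2} and Corollary~\ref{C1} are proved in Section~4,
and Theorem~\ref{T3} and Corollary~\ref{C2} in Section~5.

\section{Preliminaries}
From now on $N=2$, except in the proof of Corollary~\ref{C1}.
The letter $C$ denotes positive constants that may change from line to line.
We fix a smooth non-increasing function $\phi$ on $\R$ with $\phi=1$ on $(-\infty,1]$ and $\phi=0$ on $[2,\infty)$.

\subsection{Rearrangements and the heat semigroup}
By Chebyshev's inequality,
\begin{equation}\label{K}
(g_0+g_1)^*(s)\le s^{-1/r}\|g_0\|_{L^r}+\|g_1\|_{L^\infty},\qquad s>0,\quad 1\le r<\infty .
\end{equation}
The infimum of the right-hand side over all decompositions is $s^{-1/r}$ times the $K$-functional of the couple $(L^r,L^\infty)$ at $s^{1/r}$.
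Since $\int_0^sf^*(\tau)^2d\tau=\sup_{|E|=s}\int_E|f|^2dx$, we have
\begin{equation}\label{sets}
\|f\|_\fL^2=\sup_{0<|E|<\infty}\Phi(|E|^{-1})\int_E|f|^2\,dx .
\end{equation}
Hence $\|\cdot\|_\fL$ is a translation invariant norm, it is monotone in $|f|$, and $\|f\|_{L^2}\le\|f\|_\fL$.

The space $L^{q,\infty}$ is normable for $q>1$,
and $\|fg\|_{L^{p,\infty}}\le C\|f\|_{L^2}\|g\|_{L^{q,\infty}}$ if $1/p=1/2+1/q$.
Let $S(t):=e^{t\Delta/2}$. Young's inequality and interpolation give, for $j=0,1$ and $1<p<q\le\infty$,
\begin{equation}\label{heat}
\|\nabla^jS(t)f\|_{L^q}\le Ct^{-\frac j2-\frac1p+\frac1q}\|f\|_{L^{p,\infty}},
\qquad
\|\nabla S(t)f\|_{L^{p,\infty}}\le Ct^{-\frac12}\|f\|_{L^{p,\infty}} .
\end{equation}

\subsection{Drifts with one singular point}
In this subsection $b$ is independent of time and satisfies
\begin{equation}\label{eighth}
|x|\,|b(x)|\le\tfrac18,\qquad x\in\R^2 .
\end{equation}
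We put $L:=\frac12\Delta+b\cdot\nabla$. Solutions are taken on $[0,\infty)$.

\begin{lemma}\label{Lito}
Let $X$ be a solution starting at $x$, and let $\sigma_r:=\inf\{t:|X_t|\ge r\}$. Then
\begin{equation}\label{occ}
\E\,\sigma_r\le r^2,\qquad \E\int_0^T|X_t|^{-3/2}\,dt\le16(|x|^2+3T)^{1/4}.
\end{equation}
In particular, $X_t\ne0$ for almost every $t$.
Moreover, It\^o's formula $dF(X_t)=LF(X_t)\,dt+\nabla F(X_t)\cdot dW_t$ holds for every $F\in C(\R^2)\cap C^2(\R^2\setminus\{0\})$ such that, near the origin,
\begin{equation}\label{half}
|F(y)-F(0)|+|y||\nabla F(y)|+|y|^2|\nabla^2F(y)|\le C|y|^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
We have $1\le L|y|^2\le3$. Hence $\E\sigma_r\le r^2$ and $\E|X_T|^2\le|x|^2+3T$.
For $F_\delta(y):=(|y|^2+\delta)^{1/4}$, a direct computation and \eqref{eighth} give
$$
LF_\delta\ge\left(\tfrac18-\tfrac1{16}\right)(|y|^2+\delta)^{-3/4}.
$$
Apply It\^o's formula to $F_\delta$ and let $\delta\to0$. This proves \eqref{occ}.

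Now let $F$ satisfy \eqref{half}, and put $G_\delta(y):=(1-\phi(|y|/\delta))(F(y)-F(0))\in C^2(\R^2)$.
Near the origin $|LG_\delta|+|\nabla G_\delta|^2\le C|y|^{-3/2}$, uniformly in $\delta$.
By \eqref{occ} and dominated convergence we may let $\delta\to0$ in It\^o's formula for $G_\delta$.
\end{proof}

\begin{lemma}\label{Lcomp}
Assume also that $b$ has compact support and is smooth away from the origin.
Let $b_j$ satisfy \eqref{eighth}, with $b_j=b$ outside $B(0,2/j)$.
Let $(X^j,Y^j)$ be a pair of solutions for the drift $b_j$, with Brownian motion $W^j$, starting at $(x_j,y_j)\to(x,y)$.
Then a subsequence of $(X^j,Y^j,W^j)$ converges in law, for locally uniform convergence, to a pair of solutions for $b$ starting at $(x,y)$.
In particular, such a pair exists for all $x,y\in\R^2$.
\end{lemma}
\begin{proof}
By \eqref{eighth} and \eqref{occ}, $\E\int_0^T|b_j(X_t^j)|^{3/2}dt$ is bounded.
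So $X^j-W^j$ is bounded in probability in $C^{1/3}([0,T])$, and likewise $Y^j-W^j$. This gives tightness.
Let $(X,Y,W)$ be a limit in law.
The increments of $W$ remain independent of the past of $(X,Y,W)$, and the second bound in \eqref{occ} persists by Fatou's lemma.

The field $b^\delta:=(1-\phi(|\cdot|/\delta))b$ is bounded and Lipschitz.
For $j\ge1/\delta$, both $|b_j-b^\delta|$ and $|b-b^\delta|$ are at most $\delta^{1/2}|\cdot|^{-3/2}$. Hence
$$
\E\max_{t\le T}\left|X^j_t-x_j-W^j_t-\int_0^tb^\delta(X_s^j)\,ds\right|\le C\delta^{1/2}.
$$
Letting $j\to\infty$ and then $\delta\to0$ shows that $X$ is a solution, and the same applies to $Y$.
For the last assertion take the Lipschitz drifts $b_j=b^{1/j}$.
\end{proof}

\section{Integral estimates of $S(t)$}
Both parts of the next proposition are known; part~(1) is the estimate of Meyer and Yamazaki.
We derive them in the manner of \cite{IKT}: to bound a rearrangement at $s$, we cut a time integral at $\tau=s$ and apply \eqref{K}.

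\begin{proposition}\label{Pint}
{\rm(1)} Let $1<p<2$ and $1/q=1/p-1/2$. Then, with $C$ independent of $t>0$,
$$
\left\|\int_0^t\nabla S(\tau)F(\tau)\,d\tau\right\|_{L^{q,\infty}}\le C\sup_{0<\tau<t}\|F(\tau)\|_{L^{p,\infty}} .
$$
{\rm(2)} For $v\in H^1$ and $s>0$ we have $v^*(s)\le C\,\Phi(s^{-1})^{1/2}\|v\|_{H^1}$.
\end{proposition}
\begin{proof}
(1) Extend $F$ by zero for $\tau\ge t$, and normalize the supremum to be $1$.
Fix $r\in(p,q)$. Let $g_0$ and $g_1$ be the integrals over $(0,s)$ and $(s,\infty)$. By \eqref{heat},
$$
\|g_0\|_{L^r}\le C\int_0^s\tau^{-1-\frac1q+\frac1r}d\tau\le Cs^{\frac1r-\frac1q},
\qquad
\|g_1\|_{L^\infty}\le C\int_s^\infty\tau^{-1-\frac1q}d\tau\le Cs^{-\frac1q}.
$$
Then \eqref{K} gives $(g_0+g_1)^*(s)\le Cs^{-1/q}$.

(2) Cutting $v=\int_0^\infty e^{-\tau}S(\tau)(1-\frac12\Delta)v\,d\tau$ at $\tau=s$ gives $v=g_0+g_1$ with $g_1=e^{-s}S(s)v$.
Since $1-e^{-\lambda}\le\lambda^{1/2}$ for $\lambda\ge0$, Plancherel's theorem gives $\|g_0\|_{L^2}\le s^{1/2}\|v\|_{H^1}$.
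The Cauchy--Schwarz inequality gives
$$
\|g_1\|_{L^\infty}^2\le C\|v\|_{H^1}^2\int_{\R^2}\frac{e^{-s|\xi|^2}}{1+|\xi|^2}\,d\xi\le C\Phi(s^{-1})\|v\|_{H^1}^2 .
$$
We conclude by \eqref{K} with $r=2$.
\end{proof}

The logarithm lost in part~(2) is the one gained in \eqref{sets}. Maz'ya's truncation argument~\cite{Ma} combines the two.

\begin{proposition}\label{Phardy}
There is an absolute constant $C$ such that $\|fv\|_{L^2}\le C\|f\|_\fL\|v\|_{H^1}$.
\end{proposition}
\begin{proof}
For $k\in\mathbb Z$ put $E_k:=\{|v|>2^k\}$ and $v_k:=\min\{(|v|-2^{k-1})_+,2^{k-1}\}$.
The $v_k$ are nonnegative, their sum is $|v|$, and their gradients live on disjoint sets.
Hence $\sum_k\|v_k\|_{H^1}^2\le\|v\|_{H^1}^2$.
Since $v_k=2^{k-1}$ on $E_k$, Proposition~\ref{Pint}\,(2) yields $4^k\le C\Phi(|E_k|^{-1})\|v_k\|_{H^1}^2$ whenever $|E_k|>0$.
By \eqref{sets},
$$
\int|f|^2|v|^2\,dx\le\sum_k4^{k+1}\int_{E_k}|f|^2\,dx\le C\|f\|_\fL^2\sum_k\|v_k\|_{H^1}^2\le C\|f\|_\fL^2\|v\|_{H^1}^2 .\qedhere
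$$
\end{proof}

\section{Proof of Theorem~\ref{T2}}
We identify $\R^2$ with $\mathbb C$, so that $x^\perp=ix$.
With the Wirtinger derivatives $\partial$ and $\bar\partial$ we have $L=2\partial\bar\partial+b\,\partial+\bar b\,\bar\partial$. Put
$$
\gamma:=-a+i\omega,\qquad c_0:=-\tfrac12\re\gamma^2=\tfrac12(\omega^2-a^2)>0,\qquad \ell(x):=\log(1/|x|).
$$
For $s\ge1$ define
$$
k(s):=\frac\gamma s-\frac{\gamma(\gamma-1)}{2s^2},\qquad \beta(s):=k(s)+\frac{\gamma\re k(s)}{s+a}.
$$
Then
\begin{equation}\label{beta}
\beta(s)=\frac\gamma s+O(s^{-2}),\qquad\beta'(s)=O(s^{-2}),\qquad \beta(s)-\frac\gamma s\re\beta(s)=k(s).
\end{equation}
For small $\rho>0$, our drift is
$$
b(x):=\phi(|x|/\rho)\,\frac{\beta(\ell(x))}{\bar x}\quad(0<|x|<2\rho),\qquad b(x):=0\quad\text{otherwise}.
$$
It satisfies \eqref{asym} and, with $C$ independent of $\rho$,
\begin{equation}\label{bbound}
|b(x)|+|x||\nabla b(x)|\le\frac{C}{|x|\ell(x)},\qquad 0<|x|<2\rho .
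\end{equation}
Hence $\|b\|_{L^2}^2\le C/\ell(2\rho)$.
We fix $\rho<\varepsilon/2$ so small that \eqref{eighth} holds, $\|b\|_{L^2}\le\varepsilon$,
and $\|b\|_{L^2}$ is below the absolute constant required in Lemma~\ref{Lweak}.

We shall use two functions annihilated by $L$ in $B(0,\rho)\setminus\{0\}$.
The first is $\Psi(x):=x\,\ell(x)^\gamma$, with $\Psi(0):=0$. Writing $\ell=\ell(x)$, we have
\begin{equation}\label{DPsi}
\Psi_1:=\partial\Psi=\ell^\gamma-\frac\gamma2\ell^{\gamma-1},\qquad
\Psi_2:=\bar\partial\Psi=-\frac\gamma2\ell^{\gamma-1}\frac x{\bar x},
\end{equation}
\begin{equation}\label{DDPsi}
\partial\Psi_1=-\frac{\ell^\gamma k(\ell)}{2x},\qquad
\bar\partial\Psi_1=\partial\Psi_2=-\frac{\ell^\gamma k(\ell)}{2\bar x},\qquad
\bar\partial\Psi_2=\frac{\gamma\ell^{\gamma-1}x}{2\bar x^2}\left(1+\frac{\gamma-1}{2\ell}\right).
\end{equation}
Thus $L\Psi=\bar x^{-1}\ell^\gamma\bigl(-k+\beta-\gamma\ell^{-1}\re\beta\bigr)=0$ by \eqref{beta}.

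The second is radial. For a function of $\ell$ we have
\begin{equation}\label{radial}
L\bigl[F(\ell)\bigr]=|x|^{-2}\left(\tfrac12F''(\ell)-\re\beta(\ell)\,F'(\ell)\right).
\end{equation}
Let $\kappa(s):=\exp\bigl(2\int_1^s\re\beta\bigr)$, which is comparable to $s^{-2a}$ by \eqref{beta}, and put
$$
U(x):=\int_{\ell(x)}^\infty\kappa(s)\,ds,\qquad U(0):=0 .
$$
Then $U$ is continuous and strictly increasing in $|x|$, and $LU=0$ away from the origin.
We write $U(r)$ for its value on $|x|=r$.

\begin{lemma}\label{Lweak}
Assertion {\rm(1)} of Theorem~\ref{T2} holds, and the solutions form a strong Markov process.
\end{lemma}
\begin{proof}
Existence follows from Lemma~\ref{Lcomp}, and admissibility from \eqref{occ}.
Let $\lambda>0$ and $f\in C_c^\infty$. The Sobolev and Calder\'on--Zygmund inequalities give
$$
\|b\cdot\nabla v\|_{L^{3/2}}\le\|b\|_{L^2}\|\nabla v\|_{L^6}\le C\|b\|_{L^2}\|(\lambda-\tfrac12\Delta)v\|_{L^{3/2}},
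$$
with an absolute constant $C$.
Since $\|b\|_{L^2}$ is small, a Neumann series gives $u\in W^{2,3/2}$ with $\lambda u-Lu=f$.
This function is bounded, is H\"older continuous with exponent $2/3$, and is smooth away from the origin.

On the annulus $1/2<|y|<2$, the function $u_r(y):=u(ry)-u(0)$ is $O(r^{2/3})$ and solves
$$
\tfrac12\Delta u_r+rb(ry)\cdot\nabla u_r=r^2(\lambda u-f)(ry).
$$
By \eqref{bbound} the coefficient is bounded in $C^1$, uniformly for small $r$.
The interior Schauder estimate shows that $u$ satisfies \eqref{half}.

By Lemma~\ref{Lito}, for any solution $X$ the process $e^{-\lambda t}u(X_t)+\int_0^te^{-\lambda\tau}f(X_\tau)\,d\tau$ is a bounded martingale. Therefore
$$
\E\left[\int_0^\infty e^{-\lambda t}f(X_{s+t})\,dt\ \Big|\ \mathcal F_s\right]=u(X_s),\qquad s\ge0 .
$$
The function $u$ does not depend on the solution.
Uniqueness of Laplace transforms and induction on the number of times now determine the finite-dimensional distributions of $X$, and give the Markov property.

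By uniqueness and Lemma~\ref{Lcomp}, the law of $(X,W)$ depends continuously on $x$.
This implies the strong Markov property.
It also allows us to continue any solution on $[0,T]$ to $[0,\infty)$ on an enlarged probability space,
so the conclusions hold for solutions on $[0,T]$ as well.
\end{proof}

The main step is the construction of a Lyapunov function for pairs of solutions.
For $x\ne y$ we use the abbreviations
$$
z:=x-y,\qquad m:=\ell(z),\qquad \ell:=\ell(x),\qquad \xi:=x/z .
$$

\begin{proposition}\label{Plyap}
There are $R\ge4$, $r_0\in(0,\rho/2)$, and a continuous function $V$ on
$\mathcal O:=\{(x,y):|x|,|y|\le r_0,\ x\ne y\}$ such that
\begin{equation}\label{Vsize}
-2m\le V(x,y)\le-m .
\end{equation}
Furthermore, as long as a pair of solutions $(X,Y)$ stays in $\mathcal O$,
the process $V(X_t,Y_t)$ is the sum of a continuous local martingale and $\int_0^t\Gamma(X_s,Y_s)\,ds$, where
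\begin{equation}\label{Gamma}
\Gamma(x,y)\ge\frac{c_0}{2|x|^2\ell^2}\,\chi_{\{|\xi|\ge R\}}\qquad\text{for }(x,y)\in\mathcal O,\ x\ne0,\ y\ne0 .
\end{equation}
\end{proposition}
\begin{proof}
The constants are chosen in the order $R$, $K$, $R_1$, $r_0$.
Taking $r_0$ small makes $\ell(x)$, $\ell(y)$ and $m$ as large as we wish on $\mathcal O$.
The constants $C$ and those implicit in $O(\cdot)$ depend only on $a$, $\omega$ and $\phi$.

\smallskip\noindent
\underline{Step 1.} We begin with $V_0(x,y):=\log|\Psi(x)-\Psi(y)|$.
Let $x',y'$ be the points $x,y$, ordered so that $|y'|\le|x'|$.
Put $\ell':=\ell(x')$ and $d:=\log(|x'|/|y'|)$. Then
\begin{equation}\label{power}
|\ell(y')^\gamma-(\ell')^\gamma|\le|\gamma|(\ell')^{-a-1}d,\qquad |y'|\,d\le|x'|-|y'|\le|z| .
\end{equation}
It follows that
\begin{equation}\label{bilip}
|\Psi(x)-\Psi(y)-(\ell')^\gamma z|\le|\gamma|(\ell')^{-a-1}|z| ,
\end{equation}
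and this also holds if $y'=0$. Since $\ell'\le m+\log2$, for small $r_0$ we obtain
\begin{equation}\label{V0size}
-2m+1\le V_0\le-m-1 .
\end{equation}

Regard $W$ as a complex Brownian motion, so that $d[W,W]=0$ and $d[W,\bar W]=2\,dt$.
By Lemma~\ref{Lito} and $L\Psi=0$, the process $M:=\Psi(X)-\Psi(Y)$ satisfies
$$
dM=(\Psi_1(X)-\Psi_1(Y))\,dW+(\Psi_2(X)-\Psi_2(Y))\,d\bar W .
$$
The finite variation part of $d\log|M|$ is $-\frac12\re(M^{-2}d[M,M])$. It equals $D(X,Y)\,dt$, where
$$
D(x,y):=-2\re\frac{(\Psi_1(x)-\Psi_1(y))(\Psi_2(x)-\Psi_2(y))}{(\Psi(x)-\Psi(y))^2}.
$$

Suppose $|\xi|\ge4$, and put $\zeta:=z/x=1/\xi$ and $\eta:=\ell^{-1}+|\zeta|$.
On the segment $[x,y]$ the second derivatives of $\Psi_1$ and $\Psi_2$ are $O(\ell^{-a-1}|x|^{-2})$.
Taylor's formula, \eqref{DDPsi} and \eqref{bilip} give
\begin{align*}
\Psi_1(x)-\Psi_1(y)&=-\tfrac\gamma2\ell^{\gamma-1}\bigl(\zeta+\bar\zeta+O(\eta|\zeta|)\bigr),\\
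\Psi_2(x)-\Psi_2(y)&=-\tfrac\gamma2\ell^{\gamma-1}\tfrac x{\bar x}\bigl(\zeta-\bar\zeta+O(\eta|\zeta|)\bigr),\\
\Psi(x)-\Psi(y)&=\ell^\gamma x\zeta\bigl(1+O(\ell^{-1})\bigr).
\end{align*}
With $A(\xi):=\re(\gamma^2\xi^2/\bar\xi^{\,2})$ we conclude that
\begin{equation}\label{Dfar}
D=\frac1{|x|^2\ell^2}\left(c_0+\tfrac12A(\xi)+O(\ell^{-1}+|\xi|^{-1})\right)\qquad\text{if }|\xi|\ge4 .
\end{equation}

Next let $R\ge4$ and $|\xi|\le R$. Then $|x'|\le(R+1)|z|$, so $\ell'\ge m/2$ for small $r_0$.
By \eqref{DPsi}, \eqref{power} and \eqref{bilip},
\begin{gather*}
|\Psi_1(x)-\Psi_1(y)|\le|\gamma|(\ell')^{-a-1}(1+d),\qquad|\Psi_2(x)-\Psi_2(y)|\le|\gamma|(\ell')^{-a-1},\\
|\Psi(x)-\Psi(y)|\ge\tfrac12(\ell')^{-a}|z| .
\end{gather*}
Since $1+d\le|x'|/|y'|\le(R+1)|z|/|y'|$, we get
\begin{equation}\label{Dnear}
|D|\le CR\,\Lambda\quad\text{if }|\xi|\le R,\qquad\text{where}\quad\Lambda:=\frac1{m^2|z|}\left(\frac1{|x|}+\frac1{|y|}\right).
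\end{equation}

\smallskip\noindent
\underline{Step 2.} We remove the oscillating term $A(\xi)$ from \eqref{Dfar}.
The difference $Z:=X-Y$ has finite variation, with $dZ=(b(X)-b(Y))\,dt$.
So for a smooth function $G(x,z)$ the drift of $G(X,Z)$ is
\begin{equation}\label{gen}
\cL G:=\tfrac12\Delta_xG+b(x)\cdot\nabla_xG+(b(x)-b(y))\cdot\nabla_zG .
\end{equation}
For a function $G(y,z)$, the first two terms are taken in $y$ instead. Define
$$
V_1:=\frac{1-\phi(|\xi|/2)}{16\,\ell^2}\,A(\xi).
$$
This is a smooth function of $(x,z)$ for $z\ne0$, and it vanishes for $|\xi|\le2$.
For $|\xi|\ge2$, \eqref{bbound} gives $|b(x)-b(y)|\le C|z|\,|x|^{-2}\ell^{-1}$.
We also have $|x||\nabla_xV_1|+|z||\nabla_zV_1|+|x|^2|\nabla_x^2V_1|\le C\ell^{-2}$.
Thus the first order terms in $\cL V_1$ are $O(|x|^{-2}\ell^{-3})$, and $|\cL V_1|\le C|x|^{-2}\ell^{-2}$.
Since $\Delta A=-16|\xi|^{-2}A$,
$$
\cL V_1=\frac1{|x|^2\ell^2}\left(-\tfrac12A(\xi)+O(\ell^{-1})\right)\qquad\text{if }|\xi|\ge4 .
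$$
If $2\le|\xi|\le R$, then $|x|^{-2}\ell^{-2}\le4\Lambda$ for small $r_0$.
In view of \eqref{Dfar} and \eqref{Dnear}, we can now fix $R\ge4$, and then $K>0$, so that for all small $r_0$
\begin{equation}\label{two}
D+\cL V_1\ge\frac{3c_0}{4|x|^2\ell^2}\quad\text{if }|\xi|\ge R,\qquad\qquad
D+\cL V_1\ge-K\Lambda\quad\text{if }|\xi|\le R .
\end{equation}

\smallskip\noindent
\underline{Step 3.} We compensate the negative part in \eqref{two} by spreading it over many scales of $|\xi|$.
Because $\int^\infty dr/r=\infty$, there are $R_1>R+1$ and $\vartheta\in C^\infty([0,\infty))$ with
$$
\vartheta(r)=2(K+1)r\ \text{ on }[0,R+1],\qquad r\vartheta'(r)\ge-\frac{c_0}{20}\ \text{ on }[0,\infty),\qquad\vartheta=0\ \text{ on }[R_1,\infty).
$$
Then $h(r):=-\int_r^\infty\vartheta(s)s^{-1}ds$ is smooth on $[0,\infty)$ and vanishes for $r\ge R_1$. Define
$$
G(x,z):=m^{-2}h(|x|/|z|),\qquad V_2:=G(x,z)+G(y,z).
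$$
Lemma~\ref{Lito} applies to $F(x)=|x|$, and $G$ is a smooth function of $|x|\ge0$ and $z\ne0$.
Hence \eqref{gen} also gives the drift of $V_2(X,Y)$. With $r=|x|/|z|$ we have
\begin{equation}\label{LapG}
\tfrac12\Delta_xG=\frac{r\vartheta'(r)}{2m^2|x|^2}\ge-\frac{c_0}{40\,m^2|x|^2},
\qquad\text{and}\qquad
\tfrac12\Delta_xG=\frac{K+1}{m^2|x||z|}\quad\text{if }r\le R+1 .
\end{equation}

On the support of $V_2$ both $|x|$ and $|y|$ are at most $(R_1+1)|z|$.
There, for small $r_0$, \eqref{bbound} gives $|b(x)|+|b(y)|\le Cm^{-1}(|x|^{-1}+|y|^{-1})$.
Also $|\nabla_xG|+|\nabla_zG|\le C_hm^{-2}|z|^{-1}$, where $C_h$ denotes constants that depend on $h$ but not on $r_0$.
So the first order terms in $\cL V_2$ are bounded in absolute value by
\begin{equation}\label{first}
C_hm^{-1}\Lambda\,\chi_{\{|\xi|\le R_1+1\}} .
\end{equation}

If $|\xi|\le R$, then $|y|\le(R+1)|z|$, and \eqref{LapG} and \eqref{first} give
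$$
\cL V_2\ge(K+1-C_hm^{-1})\Lambda\ge K\Lambda
$$
for small $r_0$. If $|\xi|\ge R$, then $|y|\ge|x|/2$ and $m\ge\ell$, so for small $r_0$
$$
\cL V_2\ge-\left(\frac{5c_0}{40}+\frac{3C_h(R_1+1)}{m}\right)\frac1{|x|^2\ell^2}\ge-\frac{c_0}{4|x|^2\ell^2}.
$$
Put $V:=V_0+V_1+V_2$ and $\Gamma:=D+\cL V_1+\cL V_2$.
The last two estimates and \eqref{two} give \eqref{Gamma}.
Finally, $|V_1|+|V_2|\le C\ell^{-2}+C_hm^{-2}\le1$ for small $r_0$, so \eqref{V0size} gives \eqref{Vsize}.
\end{proof}

We next show that two solutions separate at a rate independent of their initial distance.
Put $\delta_n:=\exp(-2^n)$. Fix an integer $n_*$ with $2^{n_*-1}\ge\log R$ and $2^{n_*-2}\ge\ell(r_0/2)$.

\begin{lemma}\label{Lsep}
There is $C>0$ with the following property.
Let $k>n\ge n_*$, and let $(X,Y)$ be a pair of solutions with $X_0=0$ and $|Y_0|=\delta_k$.
Then, for all $T>0$ and $0<r\le r_0/2$,
\begin{equation}\label{sep}
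\PP\left(\max_{0\le t\le T}|X_t-Y_t|<\delta_n\right)\le\frac{r^2}T+\frac{C\,2^{-(2a-2)n}}{U(r)} .
\end{equation}
\end{lemma}
\begin{proof}
Let $Z:=X-Y$, let $\sigma:=\sigma_r$ be the exit time of $X$ from $B(0,r)$, and put
$$
\tau_j:=\sigma\wedge\inf\{t:|Z_t|\ge\delta_j\},\qquad n\le j\le k .
$$
Then $0=\tau_k\le\tau_{k-1}\le\dots\le\tau_n\le\sigma<\infty$, and $|X|,|Y|\le r_0$ up to time $\tau_n$.

\smallskip\noindent
\underline{Step 1.} Let $\theta_i:=\inf\{t:|Z_t|\le1/i\}$ for $i>1/\delta_k$.
By Proposition~\ref{Plyap}, the process $V(X,Y)$ stopped at $\tau_n\wedge\theta_i$ is a bounded nonpositive submartingale.
By \eqref{Vsize},
$$
-2^{k+1}\le V(X_0,Y_0)\le-(\log i)\,\PP(\theta_i\le\tau_n).
$$
Hence, almost surely, $\theta_i>\tau_n$ for large $i$. That is, the two solutions do not meet before $\tau_n$.

Let $n\le j<k$. If $\tau_{j+1}<\sigma\wedge\theta_i$, then $|Z|=\delta_{j+1}$ and $V\ge-2^{j+2}$ at time $\tau_{j+1}$.
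Otherwise $\tau_{j+1}\wedge\theta_i=\tau_j\wedge\theta_i$.
Since $V\le0$, optional stopping and monotone convergence as $i\to\infty$ give
$\E\int_{\tau_{j+1}}^{\tau_j}\Gamma(X_t,Y_t)\,dt\le2^{j+2}$.
Before $\tau_j$ we have $|Z|\le\delta_j$, so $\ell(X_t)\le2^{j-1}$ implies $|X_t|\ge R|Z_t|$. By \eqref{Gamma},
\begin{equation}\label{clock}
\E\int_{\tau_{j+1}}^{\tau_j}\frac{\chi_{\{\ell(X_t)\le2^{j-1}\}}}{|X_t|^2\ell(X_t)^2}\,dt\le C2^j .
\end{equation}

\smallskip\noindent
\underline{Step 2.} Define
$$
U_j(x):=\int_{\ell(x)}^\infty\phi(2^{2-j}s)\,\kappa(s)\,ds .
$$
This function is smooth and vanishes near the origin, and $0\le U-U_j\le C2^{(1-2a)j}$. By \eqref{radial},
$$
LU_j=-\frac{2^{1-j}\phi'(2^{2-j}\ell)\,\kappa(\ell)}{|x|^2}\le C2^{(1-2a)j}\,\frac{\chi_{\{\ell\le2^{j-1}\}}}{|x|^2\ell^2},
$$
because $\phi'(2^{2-j}\ell)$ vanishes unless $2^{j-2}\le\ell\le2^{j-1}$.
It\^o's formula for $U_j$ and \eqref{clock} yield
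$$
\E\,U(X_{\tau_j})-\E\,U(X_{\tau_{j+1}})\le C2^{(2-2a)j}.
$$
We sum over $n\le j<k$, using $a>1$ and $U(X_0)=0$. This gives
$$
U(r)\,\PP(\tau_n=\sigma)\le\E\,U(X_{\tau_n})\le C2^{-(2a-2)n}.
$$
On the event in \eqref{sep}, either $\sigma>T$ or $\tau_n=\sigma$.
Since $\PP(\sigma>T)\le r^2/T$ by \eqref{occ}, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Assertion (1) is Lemma~\ref{Lweak}.

We prove (2), first for $x=0$.
By Lemma~\ref{Lcomp} there are pairs of solutions starting at $(0,\delta_k)$,
and a subsequence of them converges in law to a pair $(X',Y')$, with Brownian motion $W'$, starting at $(0,0)$.
The event in \eqref{sep} is open in the path space, so \eqref{sep} holds for $(X',Y')$ and every $n\ge n_*$.
Letting $n\to\infty$ and then $r\to0$, we obtain
\begin{equation}\label{immediate}
\PP(X'\equiv Y'\text{ on }[0,T])=0\qquad\text{for every }T>0 .
\end{equation}

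Now let $x\ne0$. Let $X$ be a solution starting at $x$, and let $\tau$ be its first hitting time of the origin.
We claim that $\PP(\tau<T)>0$.
Choose $r<\rho$ with $r^2<T/8$, and then $r'\in(0,r)$ with $U(r')<U(r)/4$.
For a solution starting in $\overline{B(0,r')}$, the process $U(X)$ stopped at $\tau\wedge\sigma_r$ is a bounded martingale.
Hence $\PP(\sigma_r<\tau)\le1/4$. Also $\PP(\sigma_r\ge T/2)\le1/4$ by \eqref{occ}.
Such a solution therefore hits the origin before time $T/2$ with probability at least $1/2$.
Since $b$ is bounded outside $B(0,r')$, Girsanov's theorem shows that $X$ reaches $\overline{B(0,r')}$ before time $T/2$ with positive probability.
The claim follows from the strong Markov property.

Take $(X',Y',W')$ independent of $(X,W)$.
Follow $(X,X,W)$ up to time $\tau$, and $(X'_{t-\tau},Y'_{t-\tau},W_\tau+W'_{t-\tau})$ afterwards.
This is a pair of solutions starting at $x$.
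By \eqref{immediate}, its two components differ on $[0,T]$ almost surely on $\{\tau<T\}$. This proves (2).

Finally, $W_t=X_t-x-\int_0^tb(X_s)\,ds$, so by (1) all solutions starting at $x$ have the same joint law of $(X,W)$.
If one of them were strong on $[0,T]$, then $X=F(W)$ on $[0,T]$ for some measurable map $F$.
The same identity would then hold for every solution, which contradicts (2). This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Let $b$ be given by Theorem~\ref{T2}, and put $\hat b(x):=(b(x_1,x_2),0,\dots,0)$ on $\R^N$.
Then $\int_{B(y,r)}|\hat b|^2dx\le(2r)^{N-2}\|b\|_{L^2(\R^2)}^2$, and $\|b\|_{L^2(\R^2)}$ may be taken as small as we wish.
Append the same independent $(N-2)$-dimensional Brownian motion, started at $(x_3,\dots,x_N)$, to both members of the pair in Theorem~\ref{T2}\,(2).
\end{proof}

\section{Proof of Theorem~\ref{T3}}
Let $b$ be as in Theorem~\ref{T3}, extended by zero for $t\notin[0,T]$.
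The constant $\varepsilon_0$ is fixed in Lemma~\ref{Ljac}.
Let $\cB$ be the set of all mollifications in $(t,x)$ of the truncations $b\chi_{\{|b|\le n\}}$, $n\ge1$.
Each $\tilde b\in\cB$ is smooth, and it is bounded together with its derivatives.
By Minkowski's inequality, any decomposition $b=b_1+b_2$ induces a decomposition $\tilde b=\tilde b_1+\tilde b_2$
with the same bounds for $\sup_t\|b_1(t)\|_\fL$, $\sup_t\|b_1(t)\|_{L^2}$ and $\sup|b_2|$.
In this section constants may depend on $b$ and $T$, but never on $\tilde b\in\cB$. We write
$$
\|f\|_*:=\|f\|_{L^{16}(0,T;L^{4/3})} .
$$

\begin{lemma}\label{Lkol}
Let $\tilde b\in\cB$ and $f\in C_c^\infty(\R\times\R^2)$, and let $u$ be the bounded classical solution of
$$
\partial_tu+\tfrac12\Delta u+\tilde b\cdot\nabla u+f=0\quad\text{in }(0,T)\times\R^2,\qquad u(T)=0 .
$$
Then $\|u\|_{L^\infty}\le C\|f\|_*$.
For each $q\in(2,\infty)$, $\sup_t\|\nabla u(t)\|_{L^q}$ is bounded by a constant depending on $f$ and $q$ but not on $\tilde b$.
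\end{lemma}
\begin{proof}
By \eqref{small}, the set $\{|b_1(t)|>n\}$ has measure at most $n^{-2}$.
By \eqref{sets}, the $L^2$ norm of $b_1(t)$ on this set is at most $\Phi(n^2)^{-1/2}$.
So for each $\delta>0$ we may write $\tilde b=\tilde b_1+\tilde b_2$ with $\sup_t\|\tilde b_1(t)\|_{L^2}\le\delta$ and $|\tilde b_2|\le M_\delta$.
We have
\begin{equation}\label{duh}
u(t)=\int_0^{T-t}S(\tau)\bigl(\tilde b\cdot\nabla u+f\bigr)(t+\tau)\,d\tau .
\end{equation}
Let $q\in(2,\infty)$, $\lambda>0$, and $H:=\sup_te^{-\lambda(T-t)}\|\nabla u(t)\|_{L^{q,\infty}}$.
This is finite because $\tilde b$ is bounded.
Apply Proposition~\ref{Pint}\,(1) to the term with $\tilde b_1$, and \eqref{heat} to the term with $\tilde b_2$. We obtain
$$
H\le C_q\bigl(\delta+M_\delta\lambda^{-1/2}\bigr)H+C_q\sup_t\int_0^{T-t}\|\nabla S(\tau)f(t+\tau)\|_{L^q}\,d\tau .
$$
Choosing $\delta$ small and then $\lambda$ large, we absorb the first term.
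This bounds $\sup_t\|\nabla u(t)\|_{L^{q,\infty}}$ for every $q\in(2,\infty)$, and the $L^q$ bounds follow by interpolation.

For $q=3$ the last integral is at most $C\int\tau^{-11/12}\|f(t+\tau)\|_{L^{4/3}}d\tau\le C\|f\|_*$.
Thus $\sup_t\|\nabla u(t)\|_{L^{3,\infty}}\le C\|f\|_*$. By \eqref{duh} and \eqref{heat},
$$
\|u(t)\|_{L^\infty}\le C\int_0^{T-t}\left\{\bigl(\tau^{-5/6}+\tau^{-1/3}\bigr)\|f\|_*+\tau^{-3/4}\|f(t+\tau)\|_{L^{4/3}}\right\}d\tau\le C\|f\|_* .\qedhere
$$
\end{proof}

\begin{lemma}\label{Lkry}
Let $Y$ be an admissible solution for the drift $b$, or a solution for a drift in $\cB$. Then
\begin{equation}\label{kry}
\E\int_0^Tf(t,Y_t)\,dt\le C\|f\|_*
\end{equation}
for all Borel functions $f\ge0$, with $C$ independent of $Y$.
\end{lemma}
\begin{proof}
It suffices to bound the absolute value of the left-hand side for $f\in C_c^\infty$,
since the occupation measure then has a density in the dual space.
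For a drift in $\cB$ this follows from It\^o's formula and Lemma~\ref{Lkol}.

Let $Y$ be admissible, with exponent $\alpha>1$.
For $K>0$ let $\tau_K$ be the minimum of $T$ and the first time at which $\int_0^t|b(s,Y_s)|^\alpha ds$ reaches $K$.
Define a finite measure $\nu_K$ by $\int f\,d\nu_K:=\E\int_0^{\tau_K}f(t,Y_t)\,dt$. Then $b\in L^\alpha(\nu_K)$.

By \eqref{heat}, the function $v(t):=\int_0^{T-t}S(\tau)f(t+\tau)\,d\tau$ satisfies
$\|v\|_{L^\infty}+\|\nabla v\|_{L^\infty}\le C\|f\|_{L^5((0,T)\times\R^2)}$.
It\^o's formula for $v$ gives
\begin{equation}\label{rough}
\left|\int f\,d\nu_K\right|\le C(1+K)\|f\|_{L^5((0,T)\times\R^2)} .
\end{equation}
In particular, $\nu_K$ is absolutely continuous.
By truncating first and mollifying afterwards, we find $\tilde b_j\in\cB$ with $\tilde b_j\to b$ in $L^\alpha(\nu_K)$.

Let $u_j$ be the solution in Lemma~\ref{Lkol} for $\tilde b_j$, and let $\alpha'$ be the conjugate exponent of $\alpha$.
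It\^o's formula for $u_j$ gives
$$
\left|\int f\,d\nu_K\right|\le2\|u_j\|_{L^\infty}+\|b-\tilde b_j\|_{L^\alpha(\nu_K)}\|\nabla u_j\|_{L^{\alpha'}(\nu_K)} .
$$
The last factor is bounded in $j$, by \eqref{rough} and Lemma~\ref{Lkol} with $q=5\alpha'$.
Letting $j\to\infty$ we get $|\int f\,d\nu_K|\le C\|f\|_*$, with $C$ independent of $K$ and $\alpha$.
It remains to let $K\to\infty$.
\end{proof}

For $\tilde b\in\cB$ let $\varphi_{s,t}(x)$ be the flow defined pathwise by
$$
\varphi_{s,t}(x)=x+\int_s^t\tilde b(\tau,\varphi_{s,\tau}(x))\,d\tau+W_t-W_s ,
$$
and let $J_{s,t}(x):=D_x\varphi_{s,t}(x)$.
The next lemma is where the size of $b$ in $\fL$ matters.

\begin{lemma}\label{Ljac}
If $\varepsilon_0$ is small enough, then for every $R>0$
$$
\bigl\|\,\E|J_{s,t}(\cdot)|\,\bigr\|_{L^4(B(0,R))}\le C_R,\qquad0\le s\le t\le T,\quad\tilde b\in\cB .
$$
\end{lemma}
\begin{proof}
Fix $t$ and put $w(s,x):=\E[J_{s,t}(x)^{\mathsf T}J_{s,t}(x)]$.
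This symmetric matrix is bounded together with its derivatives.
For $v\in\R^2$, the backward Kolmogorov equation for the process $(\varphi_{s,t}(x),J_{s,t}(x)v)$, applied to $v\cdot wv$, gives
$$
\partial_sw+\tfrac12\Delta w+\tilde b\cdot\nabla w+(D\tilde b)^{\mathsf T}w+w\,D\tilde b=0,\qquad w(t)=I .
$$
Let $\psi(x):=\exp(-\sqrt{1+|x|^2})$, so that $|\nabla\psi|\le\psi$.
Multiply the equation by $\psi^2w$, and integrate by parts in the terms containing $\Delta w$ and $D\tilde b$.
With absolute constants $C$, we obtain
\begin{align*}
-\frac12\frac d{ds}\int\psi^2|w|^2dx+\frac12\int\psi^2|\nabla w|^2dx
&\le C\int\psi^2\left\{(1+|\tilde b|)|w||\nabla w|+|\tilde b||w|^2\right\}dx\\
&\le\frac14\int\psi^2|\nabla w|^2dx+C\int(1+|\tilde b|^2)\psi^2|w|^2dx .
\end{align*}
Write $\tilde b=\tilde b_1+\tilde b_2$ according to \eqref{small}.
Proposition~\ref{Phardy}, applied to the entries of $\psi w$, gives
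$$
\int|\tilde b_1|^2\psi^2|w|^2dx\le C\varepsilon_0^2\int\psi^2\bigl(|\nabla w|^2+|w|^2\bigr)dx .
$$
We fix $\varepsilon_0$ so small that the gradient term is absorbed by the left-hand side above.
Gronwall's inequality then bounds $\|\psi w(s)\|_{L^2}$ in terms of $T$ and $\sup|b_2|$.
The lemma follows because $\E|J_{s,t}(x)|\le(\operatorname{tr}w(s,x))^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
\underline{Step 1.}
Let $Y$ be as in Lemma~\ref{Lkry}, starting at $x$, and call its drift $b'$. Let $\tilde b\in\cB$.
After subtraction of $W$, the processes $Y$ and $\varphi$ solve ordinary differential equations along each path.
Differentiating $s\mapsto\varphi_{s,t}(Y_s)$, we get Alekseev's formula
$$
Y_t-\varphi_{0,t}(x)=\int_0^tJ_{s,t}(Y_s)\,(b'-\tilde b)(s,Y_s)\,ds .
$$
The random field $J_{s,t}(\cdot)$ depends only on the increments of $W$ after time $s$, so it is independent of $Y_s$.
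Put $g(s,y):=\E|J_{s,t}(y)|\,\chi_{\{s\le t,\ |y|<R\}}$.
By \eqref{kry}, H\"older's inequality and Lemma~\ref{Ljac},
\begin{equation}\label{stab}
\begin{split}
\E\left[|Y_t-\varphi_{0,t}(x)|\,;\ \max_{[0,T]}|Y|<R\right]
&\le\E\int_0^T\bigl(g\,|b'-\tilde b|\bigr)(s,Y_s)\,ds\\
&\le C_R\|b'-\tilde b\|_{L^{16}(0,T;L^2(B(0,R)))} .
\end{split}
\end{equation}

\smallskip\noindent
\underline{Step 2.}
Choose $b^n\in\cB$ with $b^n\to b$ in $L^{16}(0,T;L^2(B(0,R)))$ for every $R$.
Let $X^n$ be the strong solution for $b^n$ starting at $x$.
If $Y$ is any admissible solution for $b$, then \eqref{stab} shows that $X_t^n\to Y_t$ in probability for every $t$,
where $X^n$ is built from the Brownian motion driving $Y$.
Hence $Y$ is strong, and in a pair of admissible solutions starting at $x$ the two processes coincide.

\smallskip\noindent
\underline{Step 3.}
It remains to prove existence.
The functions $|b_1^n(t)|^{3/2}$ are bounded in $L^{4/3}$, uniformly in $n$ and $t$. So \eqref{kry} gives
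$$
\sup_n\,\E\int_0^T|b^n(t,X^n_t)|^{3/2}\,dt<\infty .
$$
Thus $X^n-W$ is bounded in probability in $C^{1/3}([0,T])$.
By \eqref{stab} with $Y=X^m$ and $\tilde b=b^n$, the sequence $X^n_t$ is Cauchy in probability for each $t$.
Consequently $X^n$ converges uniformly on $[0,T]$, in probability, to a continuous process $X$ adapted to the completed filtration of $W$.

Estimate \eqref{kry} passes to $X$ for $f\in C_c^\infty$, and hence for all Borel $f\ge0$.
In particular, $\E\int_0^T|b(t,X_t)|^{3/2}dt<\infty$. For fixed $k$ write
$$
b^n(t,X^n_t)-b(t,X_t)=(b^n-b^k)(t,X^n_t)+\bigl\{b^k(t,X^n_t)-b^k(t,X_t)\bigr\}+(b^k-b)(t,X_t).
$$
The middle term tends to zero in $L^1(0,T)$, in probability, as $n\to\infty$.
On the event that both paths stay in $B(0,R)$, the expected $L^1(0,T)$ norms of the other two terms are at most
$C\|(b^n-b^k)\chi_{B(0,R)}\|_*$ and $C\|(b^k-b)\chi_{B(0,R)}\|_*$, by \eqref{kry}.
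Letting $n$, $k$ and $R$ tend to infinity, in this order, shows that $X$ solves \eqref{P}.
It is strong and admissible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
The drift of Theorem~\ref{T2} has compact support and satisfies $b^*(s)\le Cs^{-1/2}\Phi(s^{-1})^{-1}$, by \eqref{bbound}.
It therefore belongs to $L^2(\log L)^\alpha$ for $\alpha<1$ and to $L^{2,\infty}(\log L)^\alpha$ for $\alpha\le2$.
This proves the negative statements.

For the positive statements, let $E_n:=\{|b|>n\}$, so that $|E_n|\to0$.
We apply Theorem~\ref{T3} with $b_1=b\chi_{E_n}$ and $n$ large.
If $b\in L^2(\log L)^\alpha$ with $\alpha\ge1$, then
$$
\|b\chi_{E_n}\|_\fL^2\le\int_0^{|E_n|}\Phi(s^{-1})\,b^*(s)^2\,ds\to0 .
$$
Now let $b\in L^{2,\infty}(\log L)^\alpha$ with $\alpha\ge2$.
Since $\int_0^s\tau^{-1}\Phi(\tau^{-1})^{-\alpha}d\tau\le C\Phi(s^{-1})^{1-\alpha}$ for $s\le1$, we have for large $n$
$$
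\|b\chi_{E_n}\|_\fL^2\le C\|b\|^2_{L^{2,\infty}(\log L)^\alpha}\sup_{0<s\le|E_n|}\Phi(s^{-1})^{2-\alpha}.
$$
The right-hand side tends to zero if $\alpha>2$.
If $\alpha=2$, it is at most $\varepsilon_0^2$ provided that the norm of $b$ is small enough.
\end{proof}

\end{document}
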